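\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Mass}{\mathbb{M}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
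\numberwithin{equation}{section}

\title[Minimizers with singular set of codimension five]{Area-minimizing cycles with singular set of codimension five in every homology class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every nonzero integral or mod $k$ homology class of sufficiently high codimension in a closed oriented manifold, there is a smooth metric whose area-minimizing representative is a smooth submanifold, respectively a $\Z_k$-manifold, outside a set of codimension $5$. Thus the optimal topological bound of Almgren--Browder--Caldini--De Lellis and Caldini--Skorobogatova is attained by actual minimizers. The main step is to show that every oriented cobordism class contains, modulo torsion, the link of an area-minimizing cone. For integral classes which have dimension at most $8$, or are represented by a manifold, we moreover find an open set of metrics on which the singular set has codimension exactly $5$.
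\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and main theorem}

This article compares the singularities that an area-minimizing cycle has with those that its homology class forces on it. By Almgren's theorem \cite{Almgren}, an area-minimizing integral cycle is smooth outside a set of codimension $2$. Topology asks for much less. Almgren, Browder, Caldini and De Lellis \cite{ABCD} approximate every integral cycle by cycles which are smooth outside a set of codimension $5$, and an example of Thom \cite{Thom} shows that $5$ cannot be increased. Caldini and Skorobogatova \cite{CS} obtain the same bound mod $k$ in high codimension. There the role of smooth submanifolds is played by $\Z_k$-manifolds, in which $k$ oriented sheets may meet along a common boundary.

These cycles are produced by transversality and solve no variational problem. Still, the gap between $2$ and $5$ is expected to be a feature of special metrics. For $m$-dimensional integral classes of codimension $n$, with $m,n\geq5$, Liu \cite[Conjecture 2]{Liu} conjectures that generic minimizers have singular set of dimension at most $m-5$, and that this dimension is attained on an open set of metrics. The first half of the conjecture requires at least a positive answer to the following question, whose difficulty lies in the classes with no smooth representative.

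\begin{question}\label{q:one}
Does every homology class admit even one smooth metric whose minimizers are regular outside a set of codimension $5$?
\end{question}

\begin{question}\label{q:open}
Can the singular set have codimension exactly $5$ on an open set of metrics?
\end{question}

We answer Question \ref{q:one} in high codimension, for every dimension $m$ and for both integral and mod $k$ coefficients. Throughout, $G$ denotes $\Z$ or $\Z_k$ with $k\geq2$. For a cycle $T$ we write $\Sing T$ for the set of points of $\spt T$ near which $T$ is neither a multiple of a smooth submanifold nor, when $G=\Z_k$, an embedded $\Z_k$-manifold.

\begin{thm}\label{t:main}
For every $m\geq5$ there is $n_0(m)$ with the following property. Let $\M$ be a connected closed oriented smooth manifold of dimension $m+n$ with $n\geq n_0(m)$, and let $\tau\in H_m(\M,G)$ be nonzero. Then there are a smooth Riemannian metric $g$ on $\M$ and a multiplicity one cycle $\cur\Sigma$ representing $\tau$ such that:
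\begin{enumerate}
\item $\cur\Sigma$ minimizes the $g$-mass in $\tau$, and it is the only minimizer up to sign;
\item $\Sing\cur\Sigma$ is a finite union of smooth submanifolds of dimension at most $m-5$.
\end{enumerate}
\end{thm}

\begin{remark}
The bound is optimal: for all $m,n\geq7$ there are integral classes in which every cycle $T$ has $\Ha^{m-5}(\Sing T)>0$. See Section \ref{s:sharp}.
\end{remark}

\begin{remark}
The smoothness of $g$ is the point of the theorem. A smooth metric is infinitesimally Euclidean, so every tangent cone of $\Sigma$ must minimize area in Euclidean space, and no choice of $g$ helps with this.
\end{remark}

\subsection{Further results}

A singularity whose link bounds can be removed topologically, so Theorem \ref{t:main} needs a large supply of minimizing cones with non-bounding links. We show that the Pontryagin numbers of such links are subject to no restriction.

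\begin{thm}[Cones in every cobordism class]\label{t:cones}
For every $i\geq1$, every element of $\Omega^{SO}_{4i}/\mathrm{torsion}$ is represented by a closed oriented embedded minimal submanifold of a round sphere, possibly disconnected, whose cone is area-minimizing over $\Z$ and over every $\Z_k$.
\end{thm}

The first of these cones is the cone over the Veronese $\CP^2$. We prove an $\varepsilon$-regularity theorem for its products with Euclidean spaces, which gives the following answer to Question \ref{q:open}.

\begin{thm}[Codimension exactly five on open sets]\label{t:open}
Let $\M$ and $\tau$ be as in Theorem \ref{t:main}, with $G=\Z$. Assume that $m\leq8$, or that $\tau$ is the image of the fundamental class of a closed oriented manifold. Then there is a nonempty $C^2$-open set of smooth metrics for which the singular set of every minimizer in $\tau$ is a nonempty closed Lipschitz submanifold of dimension $m-5$.
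\end{thm}

This covers, in high codimension, the $7$-dimensional classes of Thom which no manifold represents.

\begin{remark}
We do not prove Liu's conjecture. Theorem \ref{t:main} gives one metric and Theorem \ref{t:open} an open set, whereas the conjecture asks for a residual set. The codimension $n_0(m)$ is independent of $G$, but it is far larger than the one needed in \cite{CS}, and we do not estimate it.
\end{remark}

\subsection{Overview of the proof}

The Thom construction used in \cite{ABCD,CS} gives no control on the shape of the singularities. We use instead the cycles of Sullivan and Baas \cite{Sullivan,Baas}, which are locally products of cones over a fixed list of generators of the cobordism ring.

\medskip
\noindent\textbf{Main ingredients}

\smallskip
\noindent\emph{1.3.1 Minimal embeddings of the generators.} Projective spaces stop generating the cobordism ring modulo torsion in dimension $16$. We complete the list with $\CP^a$-bundles over $\CP^b$. We embed these by tensoring the two weight components of the Veronese embedding of the fibre with two different eigenspaces on the base. The result is exactly minimal when the two eigenvalues agree, and this is a Pythagorean equation. For large solutions the curvature is small enough for Lawlor's method \cite{Lawlor}.

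\smallskip
\noindent\emph{1.3.2 Retractions along strata of any depth.} Lawlor's method gives an area-nonincreasing retraction onto each cone. Such retractions behave well under products and work for any coefficients. We assemble them into one map defined near $\Sigma$, and majorize its Jacobian by a smooth function equal to $1$ on $\Sigma$. This function gives the conformal factor of the metric. The junction of $k$ sheets is handled by slicing.

\smallskip
\noindent\emph{1.3.3 Perturbation of the metric.} For $\CP^2$ the retraction decreases area strictly off the cone. Comparing the first variation formula with Stokes' theorem then shows that the excess cannot concentrate at the singular set, and the Jacobi spectrum gives its decay.

\medskip
\noindent\textbf{Previous literature}

\smallskip
Zhang \cite{Zhang1,Zhang2} developed the gluing of calibrations and metrics that makes a smooth submanifold homologically minimizing, and used it to realize oriented Lawlor cones as singularities of minimizers. Liu \cite{Liu} inserted the singularity $C(\CP^2)\times S^{m-5}$ into classes with smooth representatives. Since $\CP^2$ does not bound, he obtained open sets of metrics on which the singular set has dimension \emph{at least} $m-5$; see \cite{Liu2} for the mod $2$ theory. Theorem \ref{t:open} supplies a matching upper bound. Cones over projective spaces and Grassmannians were shown to be minimizing by Lawlor's criterion in several works, see \cite{JC} and its references. Our blow-up argument follows the scheme of Simon \cite{Simon}, and the persistence of isolated conical singularities is studied in \cite{CLW}.

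Section \ref{s:prelim} collects the topological input and Section \ref{s:cones} proves Theorem \ref{t:cones}. Theorem \ref{t:main} is proved in Section \ref{s:main} and shown to be sharp in Section \ref{s:sharp}. Section \ref{s:open} proves Theorem \ref{t:open}.

\section{Notation and preliminary results}\label{s:prelim}

\subsection{Currents}

We refer to \cite{Federer} for integral currents, and to \cite[4.2.26]{Federer} for currents mod $k$. For $\theta\in G$ we let $|\theta|$ be the least absolute value of an integer representing $\theta$. The mass measure of $T$ is $\|T\|$. We freely use the constancy theorem, the area and coarea formulas, the compactness of minimizers, and the monotonicity formula and regularity theorem of \cite{Allard}. For $P\subset S^{N-1}$ we set $C(P):=\{sp: s\geq0,\ p\in P\}$. For a map $\rho$ into a $d$-dimensional submanifold, $J\rho$ is the product of the $d$ largest singular values of $d\rho$. It bounds the Jacobian of $\rho$ along every $d$-plane.

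\subsection{Oriented cobordism}

For a closed complex manifold of even complex dimension $e$, let $s_e$ be the integral of the sum of the $e$-th powers of its Chern roots. This is a Pontryagin number, and $s_e(\CP^e)=e+1$. We use the following classical results of Milnor, Novikov and Wall, see \cite[Chapter IX]{Stong} and \cite[Chapter IV]{Rudyak}.

\begin{thm}\label{t:classical}
\begin{enumerate}
\item All torsion in $\Omega_*^{SO}$ has order $2$. The ring $\Omega^{SO}_*/\mathrm{torsion}$ is polynomial on any classes $P_i$ of dimension $4i$, $i\geq1$, such that $|s_{2i}(P_i)|$ equals $p$ if $2i+1$ is a power of a prime $p$, and equals $1$ otherwise.
\item The Thom map $MSO\to H\Z$ has a section after localization at $2$.
\end{enumerate}
\end{thm}

\subsection{Baas--Sullivan cycles}\label{s:BS}

Fix generators $P_1,P_2,\dots$ as above. If $G=\Z_k$, let also $P_0$ consist of $k$ positively oriented points. Call the resulting list $\PP$.

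A \emph{closed $\PP$-manifold} is a compact oriented $m$-manifold with corners $A$ whose boundary is a union of faces $\partial_iA$, together with compatible identifications
\[
\bigcap_{i\in I}\partial_iA\cong A_I\times\prod_{i\in I}P_i,
\]
see \cite{Baas}. Only indices with $\dim P_i<m$ occur. Choosing collars by descending induction on $I$, we obtain neighbourhoods $W_i$ of $\partial_iA$ and diffeomorphisms
\[
\big(a_I,(t_i,p_i)_{i\in I}\big):\ W_I:=\bigcap_{i\in I}W_i\longrightarrow A_I\times\prod_{i\in I}\big([0,1)\times P_i\big).
\]
For $j\notin I$, the set $W_{I\cup\{j\}}$ is a union of fibres of $a_I$, and on it $t_j$, $p_j$ and $a_{I\cup\{j\}}$ factor through $a_I$.

The associated \emph{$\PP$-cycle} $\Sigma$ is the quotient of $A$ obtained by forgetting $p_i$ wherever $t_i=0$. Put $Z_i:=\{t_i=0\}\subset\Sigma$, and call $I=\{i:z\in Z_i\}$ the \emph{type} of a point $z$. The points of type $I$ form a stratum diffeomorphic to the interior of $A_I$. Near such a point, $\Sigma$ is the product of the stratum with the cones over the $P_i$, $i\in I$. For $i\geq1$ the set $Z_i$ has dimension $m-4i-1\leq m-5$, and $\Sigma$ has a fundamental class in $H_m(\Sigma,G)$.

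\begin{pro}\label{p:BS}
Let $\M$ be a connected closed manifold and $m\geq2$. Every $\tau\in H_m(\M,G)$ equals $f_*[\Sigma]$ for some $\PP$-cycle $\Sigma$ with $A$ connected and some continuous map $f:\Sigma\to\M$.
\end{pro}

\begin{proof}
By \cite{Baas} (see also \cite[Chapter VIII]{Rudyak}), bordism of $\PP$-cycles is a homology theory $\Omega_*^\PP$, and the fundamental class gives a natural transformation $\mu:\Omega^\PP_*\to H_*(\,\cdot\,,G)$. Moreover, adding $P_i$ to the list of singularities produces a long exact sequence whose third map is multiplication by $[P_i]$.

By Theorem \ref{t:classical}(1) and these sequences, $\Omega_*^\PP(\mathrm{pt})[\frac12]=G[\frac12]$, concentrated in degree $0$. Hence $\mu[\frac12]$ is an isomorphism on finite complexes. By Theorem \ref{t:classical}(2), oriented bordism with coefficients in $G$ surjects onto homology after localization at $2$, and this map factors through $\mu$. So the cokernel of $\mu$ vanishes at every prime. Finally, interior connected sums make $A$ connected.
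\end{proof}

\section{Minimizing cones in every cobordism class}\label{s:cones}

Let $X:P\to S^{N-1}$ be a minimal immersion, with shape operators $A_\nu$. A \emph{critical pair} is a critical point $(p,q)$ of the function $X(p)\cdot X(q)$ with $p\neq q$. We set
\[
\alpha(X):=\sup_{|\nu|=1}|A_\nu|^2,\qquad \beta(X):=\sup\{|X(p)\cdot X(q)|:(p,q)\text{ a critical pair}\},
\]
where $|A_\nu|$ is the Hilbert--Schmidt norm. Equivalently, $\alpha$ is the supremum of the squared operator norm of the second fundamental form as a linear map on $\mathrm{Sym}^2TP$. A double point is a critical pair, so for $P$ closed, $\beta(X)<1$ implies that $X$ is an embedding.

\subsection{An explicit Lawlor retraction}

\begin{definition}\label{d:adm}
Let $d\geq4$ and $t_d:=\sqrt{2/(d-2)}$. A closed oriented embedded minimal submanifold $P^d\subset S^{N-1}$ is \emph{admissible} if:
\begin{itemize}
\item[(i)] for all unit normals $\nu$ and $0\leq t\leq t_d$, the operator $\mathrm{Id}-tA_\nu$ is positive definite and $\det(\mathrm{Id}-tA_\nu)^2\geq e^{-(d-2)t^2}$;
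\item[(ii)] $p\cdot q\leq(d-4)/d$ for every critical pair.
\end{itemize}
\end{definition}

The next lemma is a special case of the construction in \cite{Lawlor}.

\begin{lem}\label{l:lawlor}
If $P$ is admissible, there is a Lipschitz retraction $\rho:\R^N\to C(P)$ which is smooth with $J\rho\leq1$ on an open cone $W\supset C(P)\setminus\{0\}$, and which vanishes outside $W$. In particular, $C(P)$ is area-minimizing over $G$.
\end{lem}

\begin{proof}
Let $\vartheta:=\arctan t_d$, so that $\cos2\vartheta=(d-4)/d$. By (i) there is no focal point within distance $\vartheta$ of $P$. By (ii) every geodesic orthogonal to $P$ at both ends has length at least $2\vartheta$. So the normal injectivity radius is at least $\vartheta$, and $(s,p,t\nu)$ are coordinates on
\[
W:=\{s(p+t\nu):s>0,\ p\in P,\ |\nu|=1,\ 0\leq t<t_d\}.
\]
With $c:=(d-2)/2$ and $R:=s(1-ct^2)$, put $\rho:=Rp$ on $W$ and $\rho:=0$ elsewhere. This map is continuous and has bounded differential on $W$, so it is Lipschitz.

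The fibres of $p$ are flat, $\nabla R$ is tangent to them, and $|\nabla R|^2=(1+ct^2)^2+4c^2t^2$. On their orthogonal complement, $dp=s^{-1}(\mathrm{Id}-tA_\nu)^{-1}$. Since $|\nabla R|^2\leq e^{(2+4c)ct^2}$ and $2+4c=2d-2$, we get
\begin{equation}\label{e:jac}
(J\rho)^2=\frac{|\nabla R|^2(1-ct^2)^{2d}}{\det(\mathrm{Id}-tA_\nu)^2}\leq\frac{e^{-(d-2)t^2}}{\det(\mathrm{Id}-tA_\nu)^2}\leq1 .
\end{equation}
By the constancy theorem, $\rho$ pushes any compactly supported chain with boundary $\cur P$ onto the truncated cone, and it does not increase mass.
\end{proof}

\begin{lem}\label{l:crit}
If $d\geq8$, $\alpha\leq21/10$ and $\beta\leq(d-4)/d$, then $P$ is admissible.
\end{lem}

\begin{proof}
Here $t_d^2\leq1/3$, so the eigenvalues $x$ of $tA_\nu$ satisfy $x^2\leq0.7$. In this range $\log(1-x)\geq-x-1.4x^2$. Since $\tr A_\nu=0$, we get $2\log\det(\mathrm{Id}-tA_\nu)\geq-5.88\,t^2\geq-(d-2)t^2$.
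\end{proof}

\subsection{Projective spaces and tensor products}

\begin{example}[Veronese embeddings]\label{e:ver}
For $a\geq2$, embed $\CP^a$ in the unit sphere of the traceless Hermitian matrices by
\[
F([\zeta])=\gamma\Big(\zeta\zeta^*-\frac{\mathrm{Id}}{a+1}\Big),\qquad|\zeta|=1,\quad\gamma^2=\frac{a+1}{a}.
\]
Then $F([\zeta])\cdot F([\zeta'])=((a+1)|\langle\zeta,\zeta'\rangle|^2-1)/a$, which equals $-1/a$ at every critical pair. The normal vectors at $[\zeta]$ are the traceless Hermitian operators $\nu$ on $\zeta^\perp\cong\R^{2a}$, and $A_\nu=\nu/\gamma$. So $F$ is minimal, $\alpha(F)=2a/(a+1)<2$ and $\beta(F)\leq1/2$.

For $a=2$ we have $t_4=1$ and $\det(\mathrm{Id}-tA_\nu)=(1-t^2/3)^2$. Since $4\log(3/2)<5/3$, the Veronese $\CP^2$ is admissible, and \eqref{e:jac} gives
\begin{equation}\label{e:strict}
J\rho\leq e^{-t^2/6}.
\end{equation}
This remains true in a larger sphere. The normal injectivity radius is $\pi/3>\arctan t_4$.
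\end{example}

\begin{lem}\label{l:prod}
If $X$ and $Y$ are minimal immersions into unit spheres, then so is $X\otimes Y$, and
\[
\alpha(X\otimes Y)\leq\max\{\alpha(X),\alpha(Y),2\},\qquad\beta(X\otimes Y)\leq\max\{\beta(X),\beta(Y)\}.
\]
For a disjoint union placed in mutually orthogonal subspaces, $\alpha$ and $\beta$ are the maxima of their values on the pieces.
\end{lem}

\begin{proof}
The induced metric is the product metric. The second fundamental form on a vector $(v,w)$ is
\[
A^X(v,v)\otimes Y+X\otimes A^Y(w,w)+2\,dX(v)\otimes dY(w).
\]
It is traceless, and its three terms lie in mutually orthogonal subspaces. If $\nu$ has components $\nu_1,\nu_2,\nu_3$ in these, then $|A_\nu|^2=|A^X_{\nu_1}|^2+|A^Y_{\nu_2}|^2+2|\nu_3|^2$.

The inner product function of $X\otimes Y$ is the product of those of $X$ and $Y$. At a critical pair with nonzero value both factors are critical, and at least one is off the diagonal. The last assertion is clear.
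\end{proof}

\subsection{Projective bundles}

For $a,b\geq2$ and $w\geq1$ let
\[
Q(a,b,w):=(S^{2b+1}\times\CP^a)/S^1,\qquad e^{i\theta}\cdot(z,[\zeta_0:\zeta'])=(e^{i\theta}z,[e^{iw\theta}\zeta_0:\zeta']).
\]
This is the projectivization of $L\oplus\C^a$, where $L\to\CP^b$ is a line bundle of degree $\pm w$.

\begin{pro}\label{p:bundle}
If $w$ is a sufficiently large power of $2$, then $Q(a,b,w)$ has a minimal embedding $X$ into a round sphere with $\alpha(X)\leq21/10$ and $\beta(X)\leq3/4$.
\end{pro}

\begin{proof}
\emph{Step 1: two equal eigenvalues.} Let $H_{p,q}$ be the space of harmonic polynomials of bidegree $(p,q)$ on $\C^{b+1}$, restricted to $S^{2b+1}$. The circle acts on it with weight $p-q$. Let $\Delta_H=\Delta-\partial_\theta^2$ be the horizontal Laplacian. On $H_{p,q}$ the operator $-\Delta_H$ has eigenvalue
\[
(p+q+b)^2-(p-q)^2-b^2 .
\]
Put
\[
(\kappa_0,\kappa_1):=\begin{cases}(w^2/4-1,\ w^2/4+1)&\text{if $b$ is odd,}\\ (w^2/8-2,\ w^2/8+2)&\text{if $b$ is even.}\end{cases}
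\]
In both cases $\kappa_1^2-w^2=\kappa_0^2$. For $w$ large there are positive integers $p,q$ with $2p+b=\kappa_0$ and $2q+w+b=\kappa_1$. Then $H_{p,p}$ and $H_{q+w,q}$ have the same eigenvalue $\lambda=\kappa_0^2-b^2$, which is comparable to $w^4$.

Orthonormal bases of these two spaces, the first one real, give after normalization maps $\Phi_0,\Phi_1$ from $S^{2b+1}$ to unit spheres, of weights $0$ and $w$. By unitary invariance, $K_j(z,z'):=\langle\Phi_j(z),\Phi_j(z')\rangle$ depends only on $\langle z,z'\rangle$. The stabilizer $U(b)$ of a point is transitive on the horizontal unit vectors there. So for horizontal $v$,
\begin{equation}\label{e:hor}
\langle d\Phi_j(v),\Phi_j\rangle=0,\qquad|d\Phi_j(v)|^2=\epsilon^{-2}|v|^2,\qquad\text{where }\epsilon^2:=2b/\lambda .
\end{equation}

\emph{Step 2: the immersion.} Split the Veronese map orthogonally as $F=(F_0,F_1)$, where $F_1=\sqrt2\gamma\,\bar\zeta_0\zeta'\in\C^a$ and $F_0$ is the block diagonal part. These have weights $-w$ and $0$. Hence
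\[
X:=(\Phi_0\otimes_\R F_0,\ \Phi_1\otimes_\C F_1)
\]
descends to $Q(a,b,w)$, and $|X|^2=|F_0|^2+|F_1|^2=1$. By \eqref{e:hor},
\[
|dX(v,\eta)|^2=\epsilon^{-2}|v|^2+|dF(\eta)|^2
\]
for $v$ horizontal and $\eta$ tangent to $\CP^a$. So $X$ induces a connection metric, with totally geodesic fibres, whose Laplacian is $\epsilon^2\Delta_H+\Delta_{\CP^a}$. Therefore $\Delta X=-(2b+2a)X$, and $X$ is minimal by \cite{Takahashi}.

\emph{Step 3: the limit $w\to\infty$.} Fix $z_0\in S^{2b+1}$. For $\xi\in z_0^\perp\cong\R^{2b}$, let $\sigma(\xi)=\exp_{z_0}(\epsilon\xi)$ and $k_j(\xi,\xi'):=K_j(\sigma(\xi),\sigma(\xi'))$. In these coordinates the rescaled base metric converges smoothly to the Euclidean one, and the connection form of $L$ is $O(w\epsilon^2)=o(1)$ in every $C^l_{loc}$. So $k_j$ solves, in each variable, an elliptic equation converging smoothly to $\Delta k+2bk=0$. Since $|k_j|\leq1$, the $k_j$ are precompact in $C^\infty_{loc}$.

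The argument of $\langle\sigma(\xi),\sigma(\xi')\rangle$ is $O(\epsilon^2)$, and its modulus is $\cos(\epsilon(|\xi-\xi'|+o(1)))$. Hence every limit depends only on $|\xi-\xi'|$, and equals $1$ on the diagonal. It must then be $k(\xi-\xi')$, where $k(\xi)$ is the average of $e^{ie\cdot\xi}$ over the sphere $\{e\in\R^{2b}:|e|^2=2b\}$.

Thus, in the chart $(\xi,[\zeta])$, the inner product function of $X$ converges smoothly to that of $Y\otimes F$, where $Y(\xi)=e^{ie\cdot\xi}$ is viewed as a unit vector in $L^2$ of that sphere. The map $Y$ is isometric, and its second fundamental form sends a symmetric matrix $S$ to $(\tr S-e\cdot Se)Y$. This vanishes for $S=\mathrm{Id}$, and for traceless $S$ its squared norm is $\frac{2b}{b+1}|S|^2$. By the computation in Lemma \ref{l:prod}, $\alpha(Y\otimes F)\leq2$.

The norm of the second fundamental form depends continuously on the $4$-jet of the inner product function along the diagonal. Since $X$ is equivariant under $U(b+1)$, we conclude that $\alpha(X)\leq21/10$ for $w$ large.

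\emph{Step 4: critical pairs.} Let $R_0$ be the first zero of the radial function $k$. By its differential equation, $k$ has no critical point in $0<|\xi|\leq R_0$.

Suppose that $|\langle z,z'\rangle|=\cos t$ with $\epsilon R_0/2\leq t\leq\pi/2$. As $z''$ ranges over the orbit of $z'$ under the stabilizer of $z$, the product $\langle z',z''\rangle$ takes every value in $[\cos2t,1]$. Choose $z''$ with $\langle z',z''\rangle=\cos(\epsilon R_0)$. Then $K_j(z',z'')=o(1)$ and $K_j(z'',z)=K_j(z',z)$, so
\[
2|K_j(z',z)|\leq|\Phi_j(z')+\Phi_j(z'')|=\sqrt2+o(1).
\]
Over such base points we therefore have $|X\cdot X'|\leq\max_j|K_j|\leq 1/\sqrt2+o(1)<3/4$, uniformly.

Assume now that there are critical pairs with $|X\cdot X'|>3/4$ for arbitrarily large $w$. By equivariance and the last estimate, we may place them in the chart of Step 3, with $\xi'=0$ and $|\xi|\leq R_0/2$. A subsequence converges to a critical point of $k(\xi)\,F([\zeta])\cdot F([\zeta'])$ of absolute value at least $3/4$. Since $\beta(F)\leq1/2$, this point has $\xi=0$ and $[\zeta]=[\zeta']$. But then $q\mapsto X(p)\cdot X(q)$ has two distinct critical points converging to a nondegenerate maximum of the limit function. This contradicts the $C^2$ convergence.
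\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cones}]
Let $e=a+b$ be even. The stable Chern roots of $Q(a,b,w)$ are $x$ ($b+1$ times), $y\pm wx$ (once) and $y$ ($a$ times), with relations $x^{b+1}=0$ and $(y\pm wx)y^a=0$. Integrating along the fibre gives
\[
s_e(Q(a,b,w))=(\pm w)^b\sigma_b,\qquad\sigma_b:=\binom{e-1}{b}+(-1)^b(e-b).
\]
We have $\sigma_0=e+1=s_e(\CP^e)$, $\sigma_1=0$ and
\[
\sigma_b+2\sigma_{b-1}+\sigma_{b-2}=\binom{e+1}{b}.
\]
Let $e\geq8$. By these identities and the symmetry of binomial coefficients, the greatest common divisor of $\sigma_0,\sigma_2,\dots,\sigma_{e-2}$ equals that of the $\binom{e+1}{b}$, $1\leq b\leq e$. The latter is $p$ if $e+1$ is a power of a prime $p$, and $1$ otherwise. Since $\sigma_0$ is odd, multiplying the other $\sigma_b$ by powers of $2$ does not change this divisor.

By Theorem \ref{t:classical}(1), we may therefore take $P_i=\CP^{2i}$ for $i\leq3$. For $i\geq4$ we may take for $P_i$ a disjoint union of suitably oriented copies of $\CP^{2i}$ and of the bundles of Proposition \ref{p:bundle}.

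Modulo torsion, every class of dimension $d=4i$ is a disjoint union of products of the $P_j$, with signs. Lemma \ref{l:prod} embeds it minimally with $\alpha\leq21/10$ and $\beta\leq3/4$, and with $\beta\leq1/2$ if $d\leq12$. For $d\geq8$ it is admissible by Lemma \ref{l:crit}. For $d=4$ it is an orthogonal union of copies of $\CP^2$, whose critical pairs have $p\cdot q\in\{-1/2,0\}$, so it is admissible by Example \ref{e:ver}. Lemma \ref{l:lawlor} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

From now on $P_i\subset S^{N_i-1}$, $i\geq1$, are the admissible generators just constructed, $C_i=C(P_i)$, and $\rho_i$ are the retractions of Lemma \ref{l:lawlor}. If $G=\Z_k$, we let $P_0=\{e_1,\dots,e_k\}\subset\R^2$ be the $k$-th roots of unity, $N_0=2$ and $C_0=C(P_0)$. Let $f:\Sigma\to\M$ be given by Proposition \ref{p:BS}. All indices below satisfy $4i<m$.

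\subsection{A Euclidean model}

\begin{lem}\label{l:embed}
There are $D=D(m)$, an embedding of $\Sigma$ into $\R^D=\R^K\times\prod_i\R^{N_i}$, with coordinates $(u,(x_i)_i)$, and smooth functions $\lambda_i(u)\in[0,1]$, $i\geq1$, such that:
\begin{itemize}
\item[(a)] near each point of type $I$ we have $\Sigma=S\times\prod_{i\in I}C_i$, where $S$ is a smooth submanifold of the space of the remaining coordinates $y=(u,(x_j)_{j\notin I})$;
\item[(b)] $x_i\in C_i$ on $\Sigma$;
\item[(c)] $\lambda_i=1$ on a neighbourhood of $Z_i$ in $\R^D$, and $x_i\neq0$ on $(\Sigma\cap\spt\lambda_i)\setminus Z_i$;
\item[(d)] if $G=\Z_k$, then $\Sigma=Z_0\times C_0$ near $Z_0$.
\end{itemize}
\end{lem}

\begin{proof}
Put $x_i:=\chi(t_i)t_ip_i$, extended by zero, where $\chi\geq0$ equals $1$ on $[0,\frac12]$ and has compact support in $[0,1)$. Call a function on $\Sigma$ \emph{basic} if near each point of type $I$ it is a smooth function of $a_I$ alone. Let $h\in C_c^\infty(\operatorname{int}A_I)$, and let $\eta\in C_c^\infty([0,\frac12))$ equal $1$ near $0$. By the compatibility of the collars, $\eta(t_i)$ and $h(a_I)\prod_{i\in I}\eta(t_i)$ are basic.

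So basic functions separate points, and at each point they provide coordinates on the stratum through it. Together with the $x_i$, these coordinates are injective on a neighbourhood of the point and immerse all the strata there. By compactness there is a map $u'$ with finitely many basic components such that $(u',x)$ is injective and immerses every stratum.

The secant vectors of $u'$, and its derivatives along the strata, lie in finitely many smooth images of manifolds of dimension at most $2m$. After a generic linear projection we may thus assume that $u'$ takes values in $\R^{2m+1}$. Set $u:=(u',(\eta(t_i))_{i\geq1})$. Let $\lambda_i$ be a cutoff function of the coordinate $\eta(t_i)$, equal to $0$ below $\frac13$ and to $1$ above $\frac23$.

Near a point of type $I$, the coordinates $y$ depend only on $a_I$, while $x_i=t_ip_i$ for $i\in I$. This gives (a), and (d) follows by compactness of $Z_0$. Properties (b) and (c) hold by construction. Adding zero coordinates to $u$ makes $D$ independent of $G$.
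\end{proof}

\subsection{A smooth weight}

The junction of $k$ sheets requires the following well-known fact.

\begin{lem}\label{l:star}
A rectifiable $1$-chain mod $k$ in $\R^2$ with boundary $\sum_j\cur{\delta e_j}$ has mass at least $k\delta$.
\end{lem}

\begin{proof}
By approximation we may assume that the chain is polyhedral. Suppose that its support contains a loop, and add $s$ times the loop. The mass, computed with the norm $\dist(\cdot,k\Z)$, is concave in $s\in\R$ between consecutive values at which an edge disappears, and these values are integers. So we can delete an edge without increasing the mass.

We may therefore assume that the support is a forest. One of its trees contains all the $\delta e_j$, since the boundary of each tree has total multiplicity $0$ mod $k$. Choose a vertex $q$ of this tree such that each branch at $q$ contains at most $k/2$ of these points. The multiplicity of an edge then has norm equal to the number of points which it separates from $q$. So the mass is at least $\sum_j|\delta e_j-q|\geq\sum_j(\delta e_j-q)\cdot e_j=k\delta$.
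\end{proof}

\begin{pro}\label{p:weight}
For every open set $U'\supset\Sigma$ in $\R^D$ there are an open set $U$, with $\Sigma\subset U\subset U'$, and a smooth function $\omega>0$ on $U$, equal to $1$ on $\Sigma$, with the following property. If $T$ is an $m$-cycle over $G$ with compact support in $U$ which does not bound in $U'$, then
\[
\int\omega\,d\|T\|\geq\Ha^m(\Sigma).
\]
\end{pro}

\begin{proof}
\emph{Integer coefficients.} Let $\Psi$ be the map which keeps $u$ fixed and replaces each $x_i$, $i\geq1$, by
\[
x_i+\lambda_i(u)\big(\rho_i(x_i)-x_i\big).
\]
By (b) it fixes $\Sigma$. Let $\rho(z)$ be the point of $\Sigma$ nearest to $\Psi(z)$.

Near a point of type $I$, property (c) gives $\Psi=(\Psi'(y),(\rho_i(x_i))_{i\in I})$ with $\Psi'$ smooth. By (a) the nearest point is then unique, and
\begin{equation}\label{e:local}
\rho\big(y,(x_i)_{i\in I}\big)=\big(\rho_S(y),(\rho_i(x_i))_{i\in I}\big),
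\end{equation}
where $\rho_S$ is $\Psi'$ followed by the nearest point projection onto $S$. In particular, $\rho$ is a Lipschitz retraction of a neighbourhood of $\Sigma$ onto $\Sigma$.

Along $S$ we have $d\Psi'(v)-v=\sum_{j\notin I}\lambda_j\,(d\rho_j(v_j)-v_j)$. The $j$-th term is normal to $C_j$ in $\R^{N_j}$, and hence normal to $S$ by (b). So along $S$ the differential $d\rho_S$ is the orthogonal projection onto $TS$. It follows that $J\rho_S$ is smooth near $S$ and equals $1$ on $S$.

By \eqref{e:local} and Lemma \ref{l:lawlor}, $J\rho\leq J\rho_S$ wherever $\rho$ takes values in the top stratum. The remaining points are mapped to an $\Ha^m$-null set, and there we put $J\rho:=0$. Thus near each point of $\Sigma$ the function $J\rho$ has a smooth positive majorant equal to $1$ on $\Sigma$. A partition of unity combines these into one such majorant $\omega$ on a neighbourhood $U$. We shrink $U$ so that the segments $[z,\rho(z)]$ lie in $U'$.

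The top stratum is connected, so $\rho_\sharp T=\theta\cur\Sigma$ for some $\theta\in\Z$. Since $T$ is homologous to $\rho_\sharp T$ in $U'$, we have $\theta\neq0$. The area formula gives $\int\omega\,d\|T\|\geq|\theta|\,\Ha^m(\Sigma)$.

\emph{Coefficients in $\Z_k$.} Let $D_\delta\subset\R^2$ be the open disc of radius $\delta$, and put $\Sigma_1:=\Sigma\setminus(Z_0\times D_\delta)$. Choose $\delta$ so small that (d) holds on a neighbourhood of $Z_0\times\overline D_{2\delta}$, this set lies in $U'$, and $2\Ha^m(\Sigma_1)\geq\Ha^m(\Sigma)$.

The construction above, with $\Psi$ keeping $x_0$ fixed, defines $\rho$ near $\Sigma\setminus Z_0$. It also defines a retraction $\rho'$ onto $Z_0\subset\R^{D-2}$. In the product region, $\rho$ is the product of $\rho'$ with the nearest point projection onto $C_0$.

We replace this projection by a map $\rho_0$ defined on a thin neighbourhood of $C_0$. Near the origin, $\rho_0$ is the identity. In orthogonal coordinates $(s,v)$ along each ray,
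\[
\rho_0(s,v)=(s,v\cos\psi(s)),\qquad\psi=0\text{ for }s\leq\delta/4,\quad\psi=\pi/2\text{ for }s\geq\delta/2,
\]
with $\psi$ smooth. By Cauchy--Schwarz, $\|d\rho_0\|^2\leq1+\psi'(s)^2v^2$. The new map $\rho$ is Lipschitz near all of $\Sigma$, fixes $\Sigma$, and takes values in $\Sigma\cup(Z_0\times D_{3\delta/4})$.

Let $U_0:=\rho^{-1}(Z_0\times D_\delta)$. Consider the function equal to $J\rho'\cdot\|d\rho_0\|$ on $U_0$ and to $J\rho$ elsewhere. Near each point of $\Sigma$ it again has a smooth positive majorant equal to $1$ on $\Sigma$. We choose $\omega$ and $U$ as before.

Outside $Z_0\times\overline D_{3\delta/4}$ we have $\rho_\sharp T=\theta\cur\Sigma$ with $\theta\in\Z_k$. If $\theta=0$, then $\rho_\sharp T$ can be deformed in $U'$ into the $(m-1)$-dimensional set $Z_0$, so $T$ bounds. Hence $\theta\neq0$. The area formula gives
\[
\int_{U\setminus U_0}\omega\,d\|T\|\geq|\theta|\,\Ha^m(\Sigma_1),
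\]
which settles the case $|\theta|\geq2$.

If $|\theta|=1$, slice the restriction of $T$ to $U_0$ by $\rho'$, and push the slices to $\R^2$ by $\rho_0$. For almost every point of $Z_0$ we obtain a $1$-chain with boundary $\pm\sum_j\cur{\delta e_j}$. By the coarea formula and Lemma \ref{l:star},
\[
\int_{U_0}\omega\,d\|T\|\geq k\delta\,\Ha^{m-1}(Z_0)=\Ha^m(\Sigma\setminus\Sigma_1).
\]
Adding the two estimates completes the proof.
\end{proof}

\subsection{The metric}

\begin{proof}[Proof of Theorem \ref{t:main}]
Set $n_0:=2D+1-m$. The set $\Sigma\subset\R^D$ is compact and locally contractible, hence a neighbourhood retract. So $f$ extends to a neighbourhood of $\Sigma$. By Whitney's theorem, after a homotopy it is a smooth embedding of a smaller neighbourhood $U'$. We identify $U'$ with its image. Then $\cur\Sigma$ represents $\tau$, and (2) follows from Lemma \ref{l:embed}(a).

Take $U$ and $\omega$ from Proposition \ref{p:weight}, and give $U$ the Euclidean metric multiplied by $\omega^{2/m}$. On a tubular neighbourhood of $U$ in $\M$, choose a metric which restricts to this one and makes the projection onto $U$ a Riemannian submersion. Let $g_0$ be a metric on $\M$ which agrees with it on a neighbourhood $V$ of $\Sigma$.

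If $T\in\tau$ is supported in $V$, its projection to $U$ still represents $\tau\neq0$, so it does not bound in $U'$. Therefore
\begin{equation}\label{e:inV}
\Mass_{g_0}(T)\geq\Ha^m(\Sigma)=\Mass_{g_0}(\cur\Sigma).
\end{equation}

Let $h\geq0$ be a smooth function vanishing exactly on $\Sigma$, and put $g:=(1+\Lambda h)g_0$. We confine the minimizers by the monotonicity formula, as in \cite[Section 6]{CS}. As $\Lambda\to\infty$, the metrics $g/\Lambda$ converge smoothly to the metric $hg_0$ on a neighbourhood of $\M\setminus V$. So a $g$-minimizer whose support meets $\M\setminus V$ has mass at least $c\Lambda^{m/2}$, with $c>0$ independent of $\Lambda$. On the other hand, $\Mass_g(\cur\Sigma)=\Ha^m(\Sigma)$. Thus for $\Lambda$ large, every minimizer $T$ is supported in $V$, and by \eqref{e:inV},
\[
\Ha^m(\Sigma)\geq\Mass_g(T)\geq\Mass_{g_0}(T)\geq\Ha^m(\Sigma).
\]
So $\cur\Sigma$ is a minimizer, and $h=0$ on $\spt T$. By the constancy theorem $T=\theta\cur\Sigma$, and comparing masses gives $|\theta|=1$.
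\end{proof}

\section{Sharpness of the bound}\label{s:sharp}

The optimality of codimension $5$ for singular sets contained in skeleta is shown in \cite{ABCD} over $\Z$ and in \cite[Section 5]{CS} over $\Z_3$. The singular set of a minimizer need not lie in a skeleton, so we record the version of Thom's argument that applies to it.

\begin{pro}
For all $m,n\geq7$ there are $\M^{m+n}$ and $\tau\in H_m(\M,\Z)$ such that $\Ha^{m-5}(\Sing T)>0$ for every integral cycle $T\in\tau$.
\end{pro}

\begin{proof}
Let $\mathrm{St}$ be the composition of reduction mod $3$, the first Steenrod power and the mod $3$ Bockstein. On $L=(S^7/\Z_3)^2$ there is $x\in H^7(L,\Z)$ with $\mathrm{St}(x)\neq0$, see \cite[Th\'eor\`eme III.9]{Thom} or \cite[Section 6]{CS}. Taking products with spheres, we find $\M^{m+n}$ and $x\in H^n(\M,\Z)$ with $\mathrm{St}(x)\neq0$. Let $\tau$ be dual to $x$.

On $\M\setminus\Sing T$, the class $x$ is a locally finite combination of Thom classes of oriented normal bundles. The first Steenrod power of such a class is the reduction of an integral class. So $\mathrm{St}(x)$ vanishes on $\M\setminus\Sing T$.

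Now $\mathrm{St}(x)$ is nonzero on some smooth singular $(n+5)$-cycle mod $3$. If $\Ha^{m-5}(\Sing T)=0$, then the product of $\Sing T$ with an $(n+5)$-simplex is $\Ha^{m+n}$-null. A generic small isotopy therefore moves that cycle off $\Sing T$, which is a contradiction.
\end{proof}

\section{On the persistence of the singular set}\label{s:open}

In this section $G=\Z$, $m=5+\ell$ and $n\geq3$. We write $z=(x,y)\in\R^{5+n}\times\R^\ell$ and $r=|x|$. Let $\bC:=C(P)\times\R^\ell$, where $P\subset S^7\subset S^{4+n}$ is the Veronese $\CP^2$. The plane $\{x=0\}$ is the \emph{axis} of $\bC$. A \emph{copy} of $\bC$ is its image under a rigid motion. The Euclidean metric is $g_e$, and mass measures are computed with it.

\begin{pro}\label{p:eps}
There is $\varepsilon>0$ with the following property. Let $\|g-g_e\|_{C^2(B_1)}\leq\varepsilon$, and let $T$ be $g$-minimizing, without boundary in $B_1$, and $\varepsilon$-close to $\bC$ both as a current and as a measure. Then $\Sing T\cap\{|x|\leq\frac18,\ |y|<\frac18\}$ is the graph of a Lipschitz function on $\{|y|<\frac18\}$.
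\end{pro}

\subsection{Non-concentration}

With the notation of Lemma \ref{l:lawlor}, define
\[
\varphi:=R^4\,dR\wedge p^*\mathrm{vol}_P\wedge dy_1\wedge\dots\wedge dy_\ell
\]
on $W\times\R^\ell$, and $\varphi:=0$ elsewhere. This form is simple, has norm $J\rho$, is $C^2$ off the axis, and has coefficients homogeneous of degree $0$ in $x$. Viewing $x$ as a vector field, we have $d(\iota_x\varphi)=5\varphi$.

For an oriented $m$-plane $\pi$, put $\df(z,\pi):=1-\varphi_z(\pi)\geq0$. In integrals, $\pi$ is the tangent plane of $T$. By \eqref{e:strict}, $\df\geq c\dist(z,\bC)^2/r^2$. Since $\varphi$ is simple, in a conical neighbourhood of $\bC$ the function $\df$ is comparable to $\dist(z,\bC)^2/r^2$ plus the squared distance from $\pi$ to the oriented tangent plane of $\bC$ at the nearest point. Consequently
\begin{equation}\label{e:perp}
|x^\perp|\leq Cr\sqrt{\df}\quad\text{everywhere},
\end{equation}
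where $x^\perp$ is the component of $x$ normal to $\pi$. On the graph of a small normal field $u$, the function $\df$ is comparable to $|\nabla u|^2+|u|^2/r^2$. Finally, since $\df$ is nonnegative with controlled second derivatives,
\begin{equation}\label{e:sqrt}
|\nabla_\pi\df|+r|\nabla_z\df|\leq C\sqrt{\df}.
\end{equation}

\begin{lem}\label{l:cacc}
Let $g$ be close to $g_e$, and let $T$ be $g$-minimizing and without boundary in $B_1$, with $\|T\|(B_1)\leq2\|\bC\|(B_1)$. Let $r$ and $\df$ refer to a copy of $\bC$ whose axis meets $B_s$, where $s\leq\frac14$. Then
\[
\int_{B_s}\df\,d\|T\|\leq Cs^{-2}\int_{B_{2s}}r^2\df\,d\|T\|+Cs^m\|g-g_e\|_{C^1}.
\]
\end{lem}

\begin{proof}
Let $\chi$ be a standard cutoff function between $B_s$ and $B_{2s}$. By monotonicity, $\|T\|(B_{2s})\leq Cs^m$. The divergence of $x$ along any $m$-plane is at least $m-\ell=5$. So the first variation along $\chi^2x$ gives
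\[
\int\big(5\chi^2+\nabla\chi^2\cdot x^\top\big)\,d\|T\|\leq Cs^m\|g-g_e\|_{C^1}.
\]
The form $\chi^2\iota_x\varphi$ is $O(r)$ and the axis is $\|T\|$-null. So Stokes' theorem applies to this form and gives
\[
\int\Big(\big(5\chi^2+\nabla\chi^2\cdot x^\top\big)\varphi(\pi)+\big(d\chi^2\wedge\iota_{x^\perp}\varphi\big)(\pi)\Big)\,d\|T\|=0 .
\]
The last term is the derivative of $\varphi$ on the Grassmannian in the direction $d\chi^2|_\pi\otimes x^\perp$. By \eqref{e:perp} and \eqref{e:sqrt}, it is at most $Cr|\nabla\chi^2|\,\df$ in absolute value. Subtracting the two formulas, we get
\[
5\int\chi^2\df\,d\|T\|\leq C\int\chi|\nabla\chi|\,r\,\df\,d\|T\|+Cs^m\|g-g_e\|_{C^1}.
\]
Young's inequality completes the proof.
\end{proof}

\subsection{Jacobi fields}

\begin{lem}\label{l:jacobi}
Let $v$ be a Jacobi field on the regular part of $\bC\cap B_1$ with $\int(|\nabla v|^2+|v|^2/r^2)\leq1$. Then there is a Euclidean Killing field $K$, with $|K|\leq C$ on $B_1$, such that $\tilde v:=v-K^\perp$ satisfies
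\[
\int_{\bC\cap B_s}\big(|\tilde v|^2+r^2|\nabla\tilde v|^2\big)\leq Cs^{m+5/2}\qquad\text{for }s\leq\tfrac18 .
\]
\end{lem}

\begin{proof}
The Jacobi equation is $(\partial_r^2+\frac4r\partial_r+\Delta_y)v=r^{-2}\mathcal Jv$. Here $\mathcal J=\nabla^*\nabla-AA^*$ acts on the normal bundle of $P$, and $A$ is the second fundamental form. We compute the spectrum of $\mathcal J$ with the Casimir operator, as in \cite{Ohnita}.

The normal bundle of $P$ in $S^7$ is associated with the representation $\mathfrak{su}(2)$ of $U(2)\subset SU(3)$. It carries the canonical connection, and $AA^*$ is a scalar on it. So on this bundle $\mathcal J$ is an affine function of the Casimir operator. By Frobenius reciprocity, only nontrivial representations $V_{a,b}$ with $a\equiv b$ mod $3$ occur among its complexified sections, each at most once. The Casimir eigenvalue $\frac13(a^2+ab+b^2)+a+b$ equals $3$ on $V_{1,1}$, equals $6$ on $V_{3,0}$ and $V_{0,3}$, and is at least $8$ otherwise.

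The translations of $\R^8$ fill $V_{1,1}$ and have $\mathcal J=0$. The rotations $\mathfrak{so}(8)/\mathfrak{su}(3)$ fill $V_{3,0}\oplus V_{0,3}$ and have $\mathcal J=4$. Hence all other eigenvalues are at least $20/3$. In the directions normal to $\R^8$, $\mathcal J$ is the scalar Laplacian, with eigenvalues $0,4,\frac{32}3,\dots$. Its first two eigenspaces consist of constant and linear functions, so they also come from translations and rotations.

Expand $v=\sum_jv_j(r,y)\phi_j$ in eigensections of $\mathcal J$. Regard each $v_j$ as an $H^1$ function of $(x',y)\in\R^5\times\R^\ell$, with $r=|x'|$. The axis has zero capacity, so it is removable.

If the eigenvalue is $0$, then $v_j$ is harmonic, and $v_j=a_j+b_j\cdot y+O(|z|^2)$. If it is $4$, then $v_jx'_1/r$ is harmonic and odd in $x_1'$, and $v_j=c_jr+O(|z|^2)$. These finitely many leading terms form the normal part of a Killing field $K$. The terms $b_j\cdot y$ come from rotations mixing $x$ and $y$.

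Let $f$ be the $L^2(P)$ norm of the sum of all other modes. It satisfies $\Delta f\geq\frac{20}3f/r^2$ weakly in $\R^5\times\R^\ell$. In particular it is subharmonic, so $f\leq C$ on $B_{3/4}$. The function $r^{5/4}+|y-y_0|^2/(2\ell+1)$ is a supersolution of the same equation for $r\leq1$. Comparison on the ball of radius $\frac14$ about $(0,y_0)$ gives $f\leq Cr^{5/4}$ on $B_{1/4}$.

This proves the bound for $|\tilde v|^2$. Interior estimates on balls of radius comparable to $r$ give the bound for $r^2|\nabla\tilde v|^2$.
\end{proof}

\subsection{Excess decay and proof of Theorem \ref{t:open}}

Given a small $\theta>0$, call $(T,g,\bC')$ a \emph{configuration} if the following hold: $g(0)=g_e$; the current $T$ is $g$-minimizing and without boundary in $B_1$; $0\in\Sing T$; $\|T\|(B_1)\leq\frac32\|\bC\|(B_1)$; and $\bC'$ is a copy of $\bC$ whose axis meets $B_\theta$. Its \emph{excess} is
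\[
\bE:=\int_{B_1}\df_{\bC'}\,d\|T\|+\|g-g_e\|_{C^2}^{1/2}.
\]

\begin{lem}\label{l:decay}
There are $\theta,\varepsilon_0>0$ such that, for every configuration with $\bE\leq\varepsilon_0$, we can move $\bC'$ by a rigid motion of size at most $C\sqrt\bE$ so that dilation by $1/\theta$ gives a configuration with excess at most $\bE/2$.
\end{lem}

\begin{proof}
It suffices to prove the claim along a subsequence of any sequence of configurations with excesses $0<\bE_j\to0$. Passing to a subsequence, the copies converge, and $T_j$ converges to a positive integer multiple of their limit. For $\theta$ small, the mass bound forces multiplicity one. By Allard's theorem, the limit axis contains $0$. So after rotations, and translations tending to zero, we may assume that every copy is $\bC$.

Away from the axis, $T_j$ is the graph of a normal field $u_j$. Since $\|g_j-g_e\|_{C^2}\leq\bE_j^2$, the fields $u_j/\sqrt{\bE_j}$ subconverge in $C^1_{loc}$ to a Jacobi field $v$ with $\int(|\nabla v|^2+|v|^2/r^2)\leq C$. Take $K$ and $\tilde v$ from Lemma \ref{l:jacobi}, and let $r_j$ and $\df_j$ refer to the copy $\exp(\sqrt{\bE_j}K)\bC$.

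By \eqref{e:sqrt} we have $\df_j\leq C(\df+\bE_j/r^2)$. By monotonicity, $\|T_j\|(B_{1/2}\cap\{r\leq\sigma\})\leq C\sigma^5$ for all $\sigma$. Hence $\int_{B_{1/2}}\df_j\,d\|T_j\|\leq C\bE_j$. For fixed $\sigma$ and large $j$, the region $\{r\leq\sigma\}$ therefore contributes at most $C\sigma^2\bE_j$ to the integral of $r_j^2\df_j$. Outside this region we use the convergence of the graphs. Letting $\sigma\to0$, we obtain
\[
\limsup_{j\to\infty}\frac1{\bE_j}\int_{B_{3\theta}}r_j^2\df_j\,d\|T_j\|\leq C\int_{\bC\cap B_{3\theta}}\big(|\tilde v|^2+r^2|\nabla\tilde v|^2\big)\leq C\theta^{m+5/2}.
\]
By Lemma \ref{l:cacc}, the integral term of the dilated excess is at most $C\theta^{1/2}\bE_j$ for large $j$. Since each metric is Euclidean at the centre of the dilation, so is the metric term. The constant is independent of $\theta$, and we fix $\theta$ so that the sum is at most $\bE_j/2$. The conditions on the mass and on the axis hold for large $j$, because $T_j\to\bC$.
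\end{proof}

\begin{proof}[Proof of Proposition \ref{p:eps}]
For $\varepsilon$ small, every singular point $z\in B_{1/4}$ is close to the axis, by Allard's theorem. We centre at $z$, dilate by $2$, and make a linear change of coordinates close to the identity so that $g(z)=g_e$. This gives a configuration whose excess $\bE$ tends to $0$ with $\varepsilon$.

Iterate Lemma \ref{l:decay}. At scale $\theta^i$ the excess is at most $2^{-i}\bE$, and the direction of the axis has changed by at most $C\sqrt\bE$ in total. Allard's theorem, applied at each of these scales, shows that for $\varepsilon$ small any two singular points of $B_{1/4}$ satisfy $|x-x'|\leq|y-y'|$. So the singular set is contained in a Lipschitz graph.

It remains to exclude gaps, for which we argue as in \cite{Liu}. Suppose that the disc $\{|x|\leq\frac18\}\times\{y\}$ contains no singular point, where $|y|<\frac18$. The same then holds for nearby values of $y$, so by Sard's theorem we may assume that the disc is transverse to $\spt T$. Their intersection is a compact oriented $5$-manifold. Near $|x|=\frac18$ the current $T$ is a graph over $\bC$, so the boundary of this manifold is $\CP^2$. This is impossible, since $\CP^2$ has nonzero signature.
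\end{proof}

\begin{proof}[Proof of Theorem \ref{t:open}]
Under either hypothesis, $\tau$ is represented by a $\PP$-cycle involving only $P_1=\CP^2$. We take its connected sum with the $\PP$-cycle given by $A=\CP^2\times[0,1]\times S^{m-5}$, mapped to a point. In this way we may assume that $Z_1$ is nonempty and that the top stratum is connected.

Let $g_*$ be the metric constructed in Section \ref{s:main} from this cycle $\Sigma$. Near each point of $Z_1$ there are coordinates in which $\cur\Sigma=\pm\bC$ and $g_*$ is Euclidean at the origin. After rescaling, $\|g_*-g_e\|_{C^2}\leq\varepsilon/2$ in these coordinates.

If $g_j\to g_*$ in $C^2$, then any $g_j$-minimizers $T_j\in\tau$ subconverge, as currents and as measures, to a $g_*$-minimizer, that is to $\pm\cur\Sigma$. Cover $Z_1$ by finitely many of the regions in Proposition \ref{p:eps}. For large $j$, the set $\Sing T_j$ is a Lipschitz graph of dimension $m-5$ in each of them. By Allard's theorem it is empty outside their union. Hence the conclusion holds on a $C^2$-neighbourhood of $g_*$.
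\end{proof}

\end{document}
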